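\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\jap}[1]{\langle #1 \rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Limit circle problem for polynomial potentials]{The limit circle problem for Schr\"odinger operators with polynomial potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

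\begin{document}

\begin{abstract}
Let $V$ be an arbitrary real polynomial on $\R^n$. We prove that, for all but finitely many $h>0$, the operator $-h^2\Delta+V$ is essentially self-adjoint if and only if its quadratic form is bounded from below by $-C\jap{x}^2$. The exceptional values cannot be omitted. We deduce an algebraic criterion for essential self-adjointness for all $h$. In the plane, we show that this criterion holds exactly when almost every classical trajectory exists for all time. The main tool is an escape vector field adapted to all channels of the potential, which we construct by subanalytic geometry.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Schr\"odinger operator
\begin{align*}
P_h=-h^2\Delta+V(x),\quad h>0,
\end{align*}
with domain $C_c^\infty(\R^n)$, where $V\neq0$ is a real polynomial of degree $d$. We make no other assumption on $V$. The limit circle problem asks when $P_h$ fails to be essentially self-adjoint, or equivalently, when $P_hu=iu$ has a non-zero solution in $L^2$.

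For $n=1$ the answer is classical \cite[Appendix to X.1]{RS}. Failure occurs exactly when $V(x)/x^2\to-\infty$ at one end of the line, that is, when a classical particle can reach infinity in finite time. For general smooth potentials, classical and quantum completeness are independent \cite{RR}. Colin de Verdi\`ere and Le Bihan \cite{CL} point out that these counterexamples have no polynomial asymptotics, and they study the relation between the two notions on closed manifolds; see also \cite{T2}.

For $n\geq2$ there are many sufficient conditions for essential self-adjointness, such as $V\geq-C\jap{x}^2$; see \cite{FL} and the survey \cite{BMS}. Much less is known in the opposite direction. The results we are aware of use separation of variables or prescribe the behaviour of the potential, for instance in a tube \cite{EEM}. Taira \cite{T1} treats long-range perturbations of $-\Delta-\jap{x}^{2\alpha}$, $\alpha>1$, by microlocal analysis. There every direction is repulsive and an explicit escape function is available.

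A general polynomial may be negative only in channels which bend, branch and narrow. The zero-point energy of the transverse motion then competes with the depth of the channel, as in the models of \cite{EB,BE}. Our criterion measures this competition by means of limit polynomials.

Let $m(x)>0$ be the number for which the polynomial
\begin{align*}
V_x(y)=m(x)^{-2}V\big(x+y/m(x)\big)
\end{align*}
satisfies $\max_{|y|\leq1}|V_x(y)|=1$. For $\alpha\geq1$, let $\cL_\alpha$ be the set of limits of sequences $V_{x_j}$ with $|x_j|\to\infty$ and $m(x_j)/|x_j|^\alpha\to\infty$. With the convention $\sup\emptyset=0$, set
\begin{align*}
h(W)=\sup\{h>0\mid -h^2\Delta+W\not\geq0\text{ on }C_c^\infty(\R^n)\},\quad h_\alpha=\sup_{W\in\cL_\alpha}h(W)\in[0,\infty].
\end{align*}

\begin{thm}\label{thm1}
The set $\Sigma=\{h_\alpha\mid\alpha\geq1\}\cap(0,\infty)$ is finite. For $h\in(0,\infty)\setminus\Sigma$, the following are equivalent.
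\begin{itemize}
\item[$(a)$] $P_h$ is essentially self-adjoint.
\item[$(b)$] There is $C>0$ such that $(u,P_hu)\geq-C\|\jap{x}u\|^2$ for all $u\in C_c^\infty(\R^n)$.
\item[$(c)$] $h>h_1$.
\end{itemize}
The implications $(c)\Rightarrow(b)\Rightarrow(a)$ hold for every $h>0$.
\end{thm}

The implication $(b)\Rightarrow(a)$ is of a well-known type. The main content of the theorem is its converse.

\begin{rem}
The threshold $h_1$ can be finite and positive. For $V=x_1^8x_2^2-x_1^4$ we have $P_h\geq(h-1)x_1^4$, and $y_2^2-1\in\cL_1$, so that $h_1=1$.
\end{rem}

\begin{rem}
The equivalence of $(a)$ and $(b)$ can fail for $h\in\Sigma$. Appendix \ref{app} gives an example on $\R^3$. Theorem \ref{thm1} does not decide $(a)$ at these values.
\end{rem}

Essential self-adjointness for all $h$ can be read off from the derivatives of $V$.

\begin{thm}\label{thm2}
$P_h$ is essentially self-adjoint for every $h>0$ if and only if for each $\eta>0$ there is $C_\eta>0$ such that
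\begin{align}\label{alg}
V(x)\geq-\eta\sum_\beta|\pa^\beta V(x)|^{\frac{2}{|\beta|+2}}-C_\eta\jap{x}^2,\quad x\in\R^n.
\end{align}
Otherwise, essential self-adjointness fails for all sufficiently small $h$.
\end{thm}

By Tarski's theorem, this condition is decidable when $V$ has rational coefficients. In the next case there are no exceptional values.

\begin{cor}\label{cor1}
Let $d\geq3$. If the homogeneous part of $V$ of degree $d$ takes a negative value, then $P_h$ is not essentially self-adjoint for any $h>0$. In particular, this holds whenever $d$ is odd. If $V$ is homogeneous, then $P_h$ is essentially self-adjoint if and only if $V\geq0$.
\end{cor}

This covers the H\'enon--Heiles Hamiltonian and all odd anharmonic oscillators (see \cite[Section 3.5]{Cal}), in every dimension and without non-degeneracy assumptions. In the plane, we obtain the equivalence of classical and quantum completeness.

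\begin{thm}\label{thm3}
Let $n=2$. Then $P_h$ is essentially self-adjoint for every $h>0$ if and only if almost every trajectory of the Hamiltonian $|\xi|^2+V(x)$ exists for all time. Otherwise, the trajectories starting in some non-empty open subset of $\R^4$ reach infinity in finite time.
\end{thm}

\begin{rem}
The word ``almost'' is needed. For $V=x_1^{10}x_2^2-x_1^4$, each $P_h$ is bounded from below, while trajectories on the $x_1$-axis blow up. We do not know what replaces Theorem \ref{thm3} for $n\geq3$.
\end{rem}

To disprove essential self-adjointness, we select the deepest channel which the zero-point energy does not close, say of depth $|x|^{2\alpha}$. We must show that a wave moving outwards in it is not reflected. The Euler field $x\cdot\pa_x$ is of no use, since it crosses the walls of the channel. In Section \ref{secX} we deform it into a vector field which almost preserves $|x|^{-2\alpha}V$ and contracts no faster than the wavelength $|x|^{-\alpha}$. In Section \ref{secpf} we use this field to build a bounded observable which would increase forever under a unitary evolution.

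Several ideas come from earlier work. Limit polynomials and the scale $m$ are familiar from \cite{HN,Fe,Sh}. Adapted deformations of the Euler field were introduced by Graf \cite{Gr} for the $N$-body problem, where the channels are linear, and by Palamodov (see \cite{Pal}) for the instability of equilibria. Our induction is modelled on Lipschitz stratifications \cite{Par} and their valuative description \cite{HY}. These give Lipschitz vector fields, whereas we need a sharp one-sided bound on the derivative. The use of bounded observables with positive commutators goes back to Putnam \cite{Pu}.

We use the following notation. We write $r=|x|$, $\hat x=x/r$ and $\jap{x}=(1+|x|^2)^{1/2}$. The $L^2$ inner product $(\cdot,\cdot)$ is linear in the second variable, and $Q_h(u)=\int(h^2|\nabla u|^2+V|u|^2)dx$. We write $f\asymp g$ if $cg\leq f\leq Cg$ with positive constants. For a ball $B$, $tB$ is the concentric ball of $t$ times the radius. We fix $\chi\in C_c^\infty((-2,2),[0,1])$ with $\chi=1$ on $[-1,1]$.

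\section{Preliminary}

\subsection{Definable functions}
\emph{Definable} means globally subanalytic; semialgebraic sets and functions are definable. We use analytic cell decomposition, dimension and Puiseux expansions in one variable without comment; see \cite{DM}. We also need the preparation theorem of Lion and Rolin.

\begin{thm}[{\cite{LR}, \cite[Theorem 2.4]{CM}}]\label{prep}
Let finitely many definable subsets of $\R^N\times\R$ and definable functions of $(p,t)\in\R^N\times\R$ be given. There is a finite partition of $\R^N\times\R$, compatible with the subsets, into cylinders over definable bases. Each cylinder is the graph of an analytic definable function of $p$, or the band between two such graphs, possibly at $\pm\infty$. On each band, every given function has the form
\begin{align*}
\mu_0\,U(\mu_1,\dots,\mu_l),\quad\mu_i=c_i(p)|t-\theta(p)|^{q_i},\quad q_i\in\mathbb{Q}.
\end{align*}
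Here $c_i$ and $\theta$ are analytic and definable, $\theta$ depends only on the band, and its graph does not meet the band. The map $(\mu_1,\dots,\mu_l)$ is bounded, and $U$ is analytic and nowhere zero near the closure of its range.
\end{thm}

\subsection{Limit polynomials}
We give the polynomials of degree at most $d$ the norm $\|W\|_\infty=\max_{|y|\leq1}|W(y)|$. For $K\geq1$, define $\ell_K(x)>0$ by
\begin{align*}
\ell_K(x)^2\max_{|y-x|\leq\ell_K(x)}|V(y)|=K.
\end{align*}
This function is semialgebraic, and it is $1$-Lipschitz by inclusion of balls. We have $m=1/\ell_1$. Equivalence of norms on polynomials gives
\begin{align}\label{mest}
m\asymp\sum_\beta|\pa^\beta V|^{\frac1{|\beta|+2}},\quad c\leq m\leq C\jap{x}^{d/2},\quad cK^{\frac1{d+2}}\leq m\ell_K\leq K^{\frac12}.
\end{align}
Note that $h(W)$ is invariant under $W\mapsto\lambda^2W(\lambda\,\cdot)$, that $\{W\mid h(W)>h\}$ is open, and that $h(W)=0$ if and only if $W\geq0$.

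\begin{lem}\label{select}
$\Sigma$ is finite. If $0<h<h_1$ and $h\notin\Sigma$, there are a rational $\alpha>1$ with $h>h_\alpha$ and points $x_j$ with $|x_j|\to\infty$ such that
\begin{align}\label{Winf}
k_j^{-2}V(x_j+y/k_j)\to W_\infty(y),\quad k_j=|x_j|^\alpha,\quad h(W_\infty)>h.
\end{align}
\end{lem}

\begin{proof}
The function
\begin{align*}
M(W,\eta,r)=\max\big(\{1\}\cup\{m(x)\mid|x|=r,\ \|V_x-W\|_\infty\leq\eta\}\big)
\end{align*}
is semialgebraic. By Theorem \ref{prep}, for fixed $(W,\eta)$ we have $M\asymp r^{q(W,\eta)}$ as $r\to\infty$, and $q(W,\eta)$ ranges over a finite set of rational numbers. It is monotone in $\eta$, so it equals a number $q(W)$ for small $\eta>0$. Then $\cL_\alpha=\{W\mid q(W)>\alpha\}$, and hence $\Sigma$ is finite.

Among the $W$ with $h(W)>h$, choose one for which $\alpha=q(W)$ is largest. Then $\alpha>1$ and $h_\alpha\leq h$, and equality is excluded by $h\notin\Sigma$. Fix a small $\eta$ and let $x_j$ realize $M(W,\eta,j)$. Then $m(x_j)\asymp|x_j|^\alpha$, and a subsequence satisfies \eqref{Winf}.
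\end{proof}

\subsection{Lower bounds}

\begin{lem}\label{coer}
If $\alpha\geq1$ and $h>h_\alpha$, then for compactly supported $u\in H^1$,
\begin{align*}
Q_h(u)\geq c\|\nabla u\|^2+c\|mu\|^2-C\|\jap{x}^\alpha u\|^2.
\end{align*}
\end{lem}

\begin{proof}
Fix $h'\in(h_\alpha,h)$. Since $\ell_K$ is $1$-Lipschitz, there are balls $B_i=B(x_i,\ell_K(x_i))$ and a partition of unity $\sum\chi_i^2=1$ such that the $\frac12B_i$ have bounded overlap, $\chi_i\in C_c^\infty(\frac12B_i)$, $\chi_i\geq c$ on $\frac14B_i$ and $|\nabla\chi_i|\leq C/\ell_K$. These constants do not depend on $K$.

Call $B_i$ deep if $m(x_i)\geq M_K\jap{x_i}^\alpha$. By compactness, if $M_K$ is large, then for each deep ball there is $W\in\cL_\alpha$ with $|V_{x_i}-W|\leq1/K$ on $|y|\leq K^{1/2}$. As $-h'^2\Delta+W\geq0$, we get
\begin{align}\label{local}
Q_{h'}(\phi)\geq-\ell_K(x_i)^{-2}\|\phi\|^2,\quad\phi\in H_0^1(B_i).
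\end{align}
On the other balls, $|V|+m^2\leq C_K\jap{x}^{2\alpha}$. The IMS localization formula and \eqref{mest}, with $K$ large, show that for each $\eta>0$,
\begin{align}\label{low1}
Q_{h'}(u)\geq-\eta\|mu\|^2-C_\eta\|\jap{x}^\alpha u\|^2.
\end{align}

Rescale a deep ball to the unit ball, so that $K^{-1}\ell_K(x_i)^2V$ becomes a polynomial $w$ with $\|w\|_\infty=1$. By \eqref{local}, every limit of such polynomials as $K\to\infty$ is non-negative on the unit ball. Thus we can fix $K$ so that $\int\chi_i^2w\geq c>0$ for all deep balls. The Poincar\'e inequality on $\frac12B_i$ then gives
\begin{align*}
\int\chi_i^2V|u|^2\geq\int_{\frac12B_i}\big(c\,m^2|u|^2-C|\nabla u|^2\big).
\end{align*}
Summing over all balls, we obtain
\begin{align}\label{low2}
\int V|u|^2\geq c\|mu\|^2-C\|\nabla u\|^2-C\|\jap{x}^\alpha u\|^2.
\end{align}
Now use $Q_h(u)\geq(1-t)Q_{h'}(u)+t\int V|u|^2+(h^2-h'^2)\|\nabla u\|^2$ with \eqref{low1} and \eqref{low2}. Choose first $t$ and then $\eta$ small.
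\end{proof}

The next lemma is a Sears-type criterion; compare \cite{FL,BMS}. The logarithm is needed only in Appendix \ref{app}.

\begin{lem}\label{sears}
If $Q_h(u)\geq-C\int\jap{x}^2\log(2+|x|)|u|^2$ on $C_c^\infty(\R^n)$, then $P_h$ is essentially self-adjoint.
\end{lem}

\begin{proof}
Since $V$ is real, it suffices to show that $u\in L^2$ and $P_hu=iu$ imply $u=0$. Such a $u$ is smooth. Put $F=\Im(\bar u\nabla u)$ and $\chi_R=\chi(r/R)$. Integration by parts gives $\int\chi_R|u|^2=h^2\int\nabla\chi_R\cdot F$ and, for real $\psi,\phi\in C_c^\infty$,
\begin{align*}
Q_h(\psi e^{i\phi}u)=h^2\int(|\nabla\psi|^2+\psi^2|\nabla\phi|^2)|u|^2+2h^2\int\psi^2\nabla\phi\cdot F.
\end{align*}
Take $R=2^j$, $\phi=-R^2\sqrt j\,\chi_R$ and $\psi=\chi_{2R}-\chi_{R/2}$. The hypothesis yields
\begin{align*}
j^{-1/2}\int\chi_R|u|^2\leq C\int_{R/2\leq r\leq4R}|u|^2.
\end{align*}
The right hand side is summable in $j$, so $u=0$.
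\end{proof}

\section{Construction of an escape vector field}\label{secX}

Fix a rational number $\alpha>1$ and set
\begin{align*}
\sigma=\min(1,r^{-\alpha}),\quad W_\beta=\sigma^{2+|\beta|}\pa^\beta V,\quad J=\Big(1+\sum_\beta W_\beta^2\Big)^{1/2}.
\end{align*}
Then $\sigma|\nabla W_\beta|\leq CJ$. For $x\neq0$, let $\cK_x$ be the convex set of symmetric matrices $A$ with $A\geq-\alpha$ and $A\hat x=\hat x$.

\begin{thm}\label{field}
There are $\e>0$ and a smooth vector field $X$, defined for large $r$, such that for all $\beta$,
\begin{align}
&X\cdot x=r^2,\quad|X-x|\leq Cr^{1-\e},\quad|\pa^\beta\nabla X|\leq C_\beta r^{(\alpha-\e)|\beta|},\label{X1}\\
&\dist(\nabla X(x),\cK_x)\leq Cr^{-\e},\label{X2}\\
&|XW_\beta|\leq C\min(J,r^{-\e}J^2).\label{X3}
\end{align}
\end{thm}

The idea is as follows. Along a definable curve parametrized by $\log r$, a quantity of size $r^q$ has logarithmic derivative close to $q$. Thus larger quantities grow faster, bounded ones are almost constant, and distances larger than $\sigma$ decay at a rate at most $\alpha$. We look for a vector field which imitates this at every point.

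\subsection{Ordered vectors}
A \emph{system} $\cF$ on $\R^N$ consists of a finite partition of $\R^N$ into definable analytic submanifolds, called pieces, and a finite set of positive definable functions, including $1$, which are analytic on each piece. Let $T_p\cF$ be the tangent space at $p$ of the piece containing $p$. For $v\in T_p\cF$, put
\begin{align*}
\|v\|_\cF=\max_{f\in\cF}|v\log f|.
\end{align*}
We say that $\cF$ \emph{contains} a real function $f$ if $f$ has constant sign on each piece and $|f|$, with its zero values replaced by $1$, belongs to $\cF$. A \emph{refinement} has a finer partition and more functions. By cell decomposition, a system can be refined so as to contain finitely many given definable functions and to be compatible with finitely many given definable sets.

A finite family of pairs $(t_i,a_i)\in(0,\infty)\times\R$ is \emph{$\delta$-ordered} if
\begin{align*}
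t_i\leq t_j/\delta\quad\Longrightarrow\quad a_i\leq a_j+\delta.
\end{align*}
A vector $v\in T_p\cF$ is \emph{$\delta$-ordered} if the pairs $(f(p),v\log f)$, $f\in\cF$, are. It is \emph{$\delta$-ordered with $(t,a)$} if this remains true when $(t,a)$ is added to the family. These conditions are convex in $v$ and become weaker as $\delta$ increases. Adding a vector $w$ with $\|w\|_\cF\leq\delta$ replaces $\delta$ by $3\delta$.

\medskip
\noindent\emph{Convention.} In this section, the norms $\|v\|_\cF$ of ordered vectors, the rates $a$, and the matrices $A$ and $\nabla X$ are always bounded by a constant $K$. Each statement means the following. For every $K$ in the hypotheses, the conclusion holds for all sufficiently small $\delta$, with a larger $K$, with constants $C$, and with $\delta^*=\delta^c$ for some $c>0$. All these constants depend only on $K$, $\alpha$ and the definable data, and not on the points or vectors involved. The exponent $c$ may decrease from one occurrence to the next.
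\medskip

If $v$ is $\delta$-ordered and $\cF$ contains $f$, then
\begin{align}\label{bdd}
|vf|\leq C\delta(1+f^2).
\end{align}
Indeed, if $\delta\leq|f|\leq1/\delta$ we compare $|f|$ with $1$, and otherwise we use $|vf|\leq K|f|$.

A \emph{$\delta$-profile} of $v$ is a smooth non-decreasing function $a$ on $(0,\infty)$, with $a$, $ta'$ and $t^2a''$ bounded by $K$, such that $v$ is $\delta$-ordered with $(t,a(t))$ for every $t$.

\begin{lem}\label{profile}
A $\delta$-ordered vector has a $\delta^{1/3}$-profile $a$. If it is $\delta$-ordered with $(\ell,a_0)$, we can arrange that $|a(t)-a_0|\leq\delta$ for $\delta^{1/3}\leq t/\ell\leq\delta^{-1/3}$.
\end{lem}

\begin{proof}
Let $(t_i,a_i)$ be the given family. Put $\bar a(t)=\max\{a_i\mid t_i\leq\delta^{-1/2}t\}$, and $\bar a(t)=\min_ia_i$ if this set is empty. Then $t_i\leq\delta^{-1/2}t$ implies $a_i\leq\bar a(t)$, and $t\leq\delta^{-1/2}t_j$ implies $\bar a(t)\leq a_j+\delta$. Mollify $\bar a$ in the variable $\log t$ at scale $1$.
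\end{proof}

\begin{lem}\label{lift}
Let $\cF$ be a system on $\R^N\times\R^{N'}$ and $\rho\in\cF$. There is a system $\cF'$ on $\R^N$ with the following properties at every point $(p,q)$.
\begin{itemize}
\item[$(i)$] Each $w\in T_p\cF'$ has a lift $\tilde w\in T_{(p,q)}\cF$ with $\|\tilde w\|_\cF\leq C\|w\|_{\cF'}$.
\item[$(ii)$] If $v\in T_p\cF'$ has a $\delta$-profile $a$, it has a $\delta^*$-ordered lift $\tilde v\in T_{(p,q)}\cF$ with $|\tilde v\log\rho-a(\rho(p,q))|\leq\delta^*$.
\end{itemize}
\end{lem}

\begin{proof}
First let $q=t$ be a single variable. Apply Theorem \ref{prep} to the pieces and functions of $\cF$. It suffices to treat one cylinder and then take a common refinement. We take $\cF'$ compatible with its base and containing the coefficients $c_i$. On a graph $t=\xi(p)$, we put the functions $f(p,\xi(p))$ into $\cF'$ and take the lift tangent to the graph.

On a band, every lift belongs to $T_{(p,t)}\cF$. Call \emph{monomials} the function $1$ and all non-zero $|\mu_i|$ occurring in the prepared functions. Let $\mu$ be the leading monomial of $\rho$ if its exponent is non-zero, and let $\mu=|t-\theta|$ otherwise. A lift is determined by the derivative of $\log\mu$ along it, which can be prescribed freely. The quotient of two monomials has the form $g(p)$ or $(\mu/g(p))^\gamma$ with $\gamma\neq0$. Put all these functions $g$ into $\cF'$.

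For $(i)$, take $\tilde w\log\mu=0$. For $(ii)$, take $\tilde v\log\mu=a(\rho)$ in the first case, where $\mu\asymp\rho$, and $\tilde v\log\mu=a(\mu)$ in the second. In both cases $v$ is $\delta^*$-ordered with $(\mu,\tilde v\log\mu)$. By the form of the quotients, the monomials and their logarithmic derivatives form a $\delta^*$-ordered family. As in \eqref{bdd}, the bounded monomials have derivatives $O(\delta^*)$, and hence so do the factors $U$. Thus $\tilde v$ is $\delta^*$-ordered. The estimate of $\tilde v\log\rho$ follows in the first case. It also follows in the second, since the leading monomial of $\rho$ then belongs to $\cF'$.

In general, introduce a variable $t$ between $p$ and $q$. Refine the pull-back of $\cF$ so that it contains $t$ and $t-\rho(p,q)$. At the point $(p,\rho(p,q),q)$, lift first to $(p,t)$, with $t$ as the distinguished function. Then lift one variable at a time, using Lemma \ref{profile} at each step. The final lift is tangent to $t=\rho$, which gives the estimate of $\tilde v\log\rho$.
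\end{proof}

\begin{lem}\label{transport}
Each system $\cF$ on $\R^n$ has a refinement $\cF^+$ with the following properties for all $p,b,x\in\R^n$.
\begin{itemize}
\item[$(i)$] For $w\in T_b\cF^+$ there is $w'\in T_x\cF$ with
\begin{align*}
\|w'\|_\cF\leq C\|w\|_{\cF^+},\quad|w'-w|\leq C|x-b|\,\|w\|_{\cF^+}.
\end{align*}
\item[$(ii)$] Let $v\in T_p\cF^+$ have a $\delta$-profile $a$, and put $\rho=(|x-b|^2+\sigma(p)^2)^{1/2}$. There are $v_b'\in T_b\cF$ and $v_x'\in T_x\cF$ such that $v_x'$ is $\delta^*$-ordered with $(\rho,a(\rho))$ and
\begin{align*}
|v_b'-v|\leq C|b-p|,\quad|v_x'-v_b'-a(\rho)(x-b)|\leq\delta^*\rho.
\end{align*}
\end{itemize}
\end{lem}

\begin{proof}
For $(i)$, use Lemma \ref{lift} to lift from $b$ to $(b,x)$, with a system which refines $\cF$ in the variable $x$ and contains the $x_i-b_i$. For $(ii)$, lift from $p$ to $(p,b,x)$, with a system which refines $\cF$ in both $b$ and $x$ and contains $\rho$, $b_i-p_i$ and $(x_i-b_i)/\rho$. Apply \eqref{bdd} to the bounded functions $(x_i-b_i)/\rho$.
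\end{proof}

\subsection{Sheets}
A \emph{sheet} of dimension $j$ is, after a permutation of the coordinates, the graph $\Gamma\subset\R^n$ of a definable analytic map $\gamma$ with bounded derivative on an open set $U\subset\R^j$. Every definable set is a finite union of sheets. To see this, split its cells according to a coordinate plane on which the tangent space projects with largest Jacobian, and decompose into cells again.

\begin{lem}\label{sheet}
Let $\Gamma$ be a sheet of dimension $j\geq1$ which is a union of pieces of $\cF$. There is a closed definable set $Z\supset\overline\Gamma\setminus\Gamma$ with $\dim Z<j$ such that, for $b=(y,\gamma(y))\in\Gamma\setminus Z$,
\begin{align*}
T_b\cF=T_b\Gamma,\quad\|w\|_\cF\leq\frac{C|w|}{\dist(b,Z)}\ \text{ for }w\in T_b\Gamma,\quad B\big(y,\dist(b,Z)/C\big)\subset U.
\end{align*}
\end{lem}

\begin{proof}
Prepare the functions $f(y,\gamma(y))$, $f\in\cF$, with respect to each variable $y_i$ in turn. Let $Z'\subset\R^j$ be the union of the boundaries of $U$, of all the cylinders obtained in $U$, and of the projections of the pieces in $\Gamma$. Then $\dim Z'<j$. On $U\setminus Z'$, Theorem \ref{prep} gives
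\begin{align*}
|\pa_{y_i}\log f|\leq C/|y_i-\theta|\leq C/\dist(y,Z').
\end{align*}
Let $Z$ be the part of $\overline\Gamma$ lying over $Z'$. It is contained in the union of $\overline\Gamma\setminus\Gamma$ and the graph over $U\cap Z'$, so $\dim Z<j$. Lifting a shortest segment from $y$ to $Z'$, we see that $\dist(b,Z)\leq C\dist(y,Z')$.
\end{proof}

\subsection{Induction on the singular set}
Fix a system $\cF_0$ on $\R^n$ containing $\sigma$. All systems in this subsection refine $\cF_0$.

\begin{defn}
A smooth vector field $X$ is \emph{$\delta$-admissible} if, at each point $x$ of its domain, $\dist(\nabla X(x),\cK_x)\leq\delta$ and $X(x)$ lies within $\delta\sigma(x)$ of a $\delta$-ordered vector of $T_x\cF_0$.

Let $B=B(z,\ell)$ with $\max(1,\ell)\leq\delta|z|$. A \emph{$\delta$-model} for $\cF$ on $B$ is an affine vector field $L$ with symmetric linear part $A$, together with a rate $a_0$, such that:
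\begin{itemize}
\item $|L(z)-z|\leq\delta|z|$, $\dist(A,\cK_z)\leq\delta$ and $A\geq a_0-\delta$;
\item for each $x\in10B$ there is $v_x\in T_x\cF$ which is $\delta$-ordered with $(\ell,a_0)$ and satisfies $|v_x-L(x)|\leq\delta\ell$.
\end{itemize}

A closed definable set $S$ has \emph{property} (P) if there is a system $\cF$ such that, for each $\delta$-model $L$ for $\cF$ on a ball $B$ with
\begin{align*}
\ell\leq\max\big(\sigma(z),\delta\dist(z,S)\big),
\end{align*}
there is a $\delta^*$-admissible $X$ on $B$ with $|X-L|\leq\delta^*\ell$.
\end{defn}

If $\ell\leq\sigma(z)$, we can take $X=L$. Hence $\R^n$ has property (P). We shall reduce it to a finite set. The first step is a patching lemma.

\begin{lem}\label{patch}
Let $S$ have property {\rm(P)} with the system $\cF$. On an open set $\Omega\subset\{r\geq1/\delta\}$, let $\rho>0$ be $1$-Lipschitz with $\rho\leq Kr$ and $\rho\leq K\max(\sigma,\dist(\cdot,S))$. Suppose that a $C^1$ vector field $Y$, symmetric matrices $\tilde A(x)$ and rates $\tilde a(x)$ satisfy the following on $\Omega$.
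\begin{itemize}
\item[$(i)$] $|Y-x|\leq\delta r$, $|\nabla Y-\tilde A|\leq\delta$, $\dist(\tilde A,\cK_x)\leq\delta$, $\tilde A\geq\tilde a-\delta$ and $|\nabla\tilde A|+|\nabla\tilde a|\leq K/\rho$.
\item[$(ii)$] $Y(x)$ lies within $\delta\rho(x)$ of a vector of $T_x\cF$ which is $\delta$-ordered with $(\rho(x),\tilde a(x))$.
\end{itemize}
Then on $\Omega'=\{x\in\Omega\mid\dist(x,\pa\Omega)>\rho(x)/K\}$ there is a $\delta^*$-admissible $X$ with $|X-Y|\leq\delta^*\rho$.
\end{lem}

\begin{proof}
Put $\eta=\delta^{1/2}$. Cover $\Omega'$ with bounded overlap by balls $B_i=B(z_i,\ell_i)$, where $z_i\in\Omega'$ and $\ell_i=\eta\rho(z_i)$. Take a subordinate partition of unity $\chi_i$ with $|\nabla\chi_i|\leq C/\ell_i$. Put $L_i(x)=Y(z_i)+\tilde A(z_i)(x-z_i)$. On $10B_i$ we have $|L_i-Y|\leq C\eta\ell_i$ and $|\tilde a-\tilde a(z_i)|\leq C\eta$. Since $\delta\rho(z_i)=\eta\ell_i$, it follows that $L_i$, with the rate $\tilde a(z_i)$, is a $C\eta$-model on $B_i$. Also $\ell_i\leq\max(\sigma(z_i),C\eta\dist(z_i,S))$.

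Property (P) gives $\delta^*$-admissible fields $X_i$ on $B_i$ with $|X_i-Y|\leq\delta^*\ell_i$. For $X=\sum\chi_iX_i$ we have
\begin{align*}
\nabla X=\sum\chi_i\nabla X_i+\sum(X_i-Y)\otimes\nabla\chi_i.
\end{align*}
The second sum is $O(\delta^*)$, and the conditions in the definition of admissibility are convex.
\end{proof}

\begin{prop}\label{step}
Let $S_0$ be closed and definable, and let $\Gamma$ be a sheet with $\dim\Gamma\geq1$. If $S=S_0\cup\overline\Gamma$ has property {\rm(P)}, then so does $S_0\cup Z$ for some closed definable $Z$ with $\dim Z<\dim\Gamma$.
\end{prop}

\begin{proof}
Let $\cF$ be the system for $S$, and let $\Pi_b$ be the orthogonal projection onto $T_b\Gamma$. Take a refinement $\cF_1$ of $\cF^+$ which is compatible with $\Gamma$ and contains the entries of $\Pi_b$, extended by zero. Let $Z$ be given by Lemma \ref{sheet} for $\Gamma$ and $\cF_1$. We prove (P) for $S_0\cup Z$ with the system $\cF_1^+$.

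Consider a $\delta$-model for $\cF_1^+$ on $B=B(z,\ell)$, with the notation of the definition. We may assume that
\begin{align*}
\sigma(z)<\ell\leq\delta\dist(z,S_0\cup Z).
\end{align*}
If $\Gamma\cap3B=\emptyset$, apply Lemma \ref{patch} on $2B$ with $Y=L$ and $\rho=\ell$.

Otherwise fix $p\in\Gamma\cap3B$ and put $\Pi=\Pi_p$. By Lemma \ref{sheet}, near $p$ the sheet is a graph over a ball of radius $\ell/(C\delta)$, on which $|\nabla\Pi_b|\leq C\delta/\ell$ and hence $|\nabla^2\gamma|\leq C\delta/\ell$. Therefore each $x\in2B$ has a unique nearest point $b=b(x)\in\Gamma\cap7B$, which depends smoothly on $x$. Put
\begin{align*}
u=x-b,\quad\rho=(|u|^2+\sigma(p)^2)^{1/2}\leq6\ell.
\end{align*}
Then $|u|=\dist(x,S)$, and
\begin{align}\label{near}
\nabla b=\Pi+O(\delta),\quad\Pi_b=\Pi+O(\delta),\quad|\Pi u|\leq C\delta|u|,\quad\nabla\rho=u/\rho.
\end{align}

\emph{Step 1. The model is a dilation in the normal directions.} Let $|x-p|=\ell$. Take a profile of $v_x$ as in Lemma \ref{profile}. Apply Lemma \ref{transport} $(ii)$ to $\cF_1$, with $(x,x,p)$ in place of $(p,b,x)$. It shows that $v_x+a_0(p-x)$ lies within $\delta^*\ell$ of $T_p\Gamma$. On the other hand, $v_x=v_p+A(x-p)+O(\delta\ell)$ and $v_p\in T_p\Gamma$. Hence $(1-\Pi)(A-a_0)=O(\delta^*)$. Since $A$ is symmetric,
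\begin{align}\label{normal}
(A-a_0)(1-\Pi)=O(\delta^*).
\end{align}

\emph{Step 2. The new vector field.} Let $a$ be a profile of $v_p$ as in Lemma \ref{profile}. Since $|v_p-p|\leq C\delta|p|$, we have $v_p\log\sigma=-\alpha+O(\delta)$. As $\sigma(p)\leq\rho\leq6\ell$, it follows that
\begin{align}\label{rate}
-\alpha-\delta^*\leq a(\rho)\leq a_0+\delta^*.
\end{align}
On $2B$ define
\begin{align*}
Y(x)=\Pi_bL(b)+a(\rho)u,\quad\tilde A=\Pi A\Pi+a(\rho)(1-\Pi)+\frac{a'(\rho)}{\rho}\,u\otimes u,\quad\tilde a=a(\rho).
\end{align*}
Because $v_b\in T_b\Gamma$, we have $\Pi_bL(b)=L(b)+O(\delta\ell)$. By \eqref{near} and \eqref{normal}, $Au=a_0u+O(\delta^*\ell)$. Moreover $|a(\rho)-a_0|\leq\delta$ unless $|u|\leq\delta^{1/3}\ell$. Thus
\begin{align}\label{YL}
|Y-L|\leq\delta^*\ell.
\end{align}

For a unit vector $e\in T_b\Gamma$, the symmetry of the second fundamental form gives $(\pa_e\Pi_b)v_b=(\pa_{v_b}\Pi_b)e$. This is $O(\delta)$ by \eqref{bdd}, although $|v_b|$ is large. Hence $(\pa_e\Pi_b)L(b)=O(\delta)$, and \eqref{near} yields $\nabla Y=\tilde A+O(\delta)$.

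By \eqref{rate} and $a'\geq0$, we have $\tilde A\geq\tilde a-\delta^*$ and $\tilde A\geq-\alpha-\delta^*$. Since $v_p\in T_p\Gamma$, we have $\Pi\hat x=\hat x+O(\delta)$. Together with \eqref{near} and $A\hat x=\hat x+O(\delta)$, this gives $\tilde A\hat x=\hat x+O(\delta)$. Thus $\dist(\tilde A,\cK_x)\leq\delta^*$. The bounds on the profile give $|\nabla\tilde A|+|\nabla\tilde a|\leq C/\rho$. So hypothesis $(i)$ of Lemma \ref{patch} holds with $\delta^*$.

\emph{Step 3. Approximation by ordered vectors.} Apply Lemma \ref{transport} $(ii)$ to $\cF_1$, the vector $v_p$ and the points $(p,b,x)$. We obtain $v_b'\in T_b\Gamma$ and $v_x'\in T_x\cF_1$. The vector $w=\Pi_bL(b)-v_b'$ is tangent to $\Gamma$ and satisfies $|w|\leq C\ell$. By Lemma \ref{sheet}, $\|w\|_{\cF_1}\leq C\delta$. Since $\cF_1$ refines $\cF^+$, Lemma \ref{transport} $(i)$ gives $w'\in T_x\cF$ with $\|w'\|_\cF\leq C\delta$ and $|w'-w|\leq C\delta\rho$. Then $v_x'+w'\in T_x\cF$ is $\delta^*$-ordered with $(\rho,a(\rho))$, and
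\begin{align*}
v_x'+w'=v_b'+a(\rho)u+w+O(\delta^*\rho)=Y(x)+O(\delta^*\rho).
\end{align*}
This is hypothesis $(ii)$. Lemma \ref{patch} on $\Omega=2B$ and \eqref{YL} finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{field}}
Let $\mathcal G$ be a system containing $\sigma$ and all $W_\beta$, and take $\cF_0=\mathcal G^+$. Start from $S=\R^n$. At each stage, write $S$ as a finite union of closures of sheets, and use Proposition \ref{step} to replace one of the largest dimension by finitely many of smaller dimension. After finitely many steps we find that some finite set $S$ has property (P), with a system $\cF$.

For any system on the line, Puiseux expansion shows that $p\,\pa_p$ is $p^{-c}$-ordered for some $c>0$ and all large $p$. Use Lemma \ref{lift} to lift it to $(p,x)$ with $p=|x|$, for a system which refines $\cF$ and contains $p$ and the $x_i/p$. For large $x$ we obtain a vector of $T_x\cF$ which is $r^{-c}$-ordered with $(r,1)$ and lies within $r^{1-c}$ of $x$, with a smaller $c$. Therefore Lemma \ref{patch} applies on $R/8<r<8R$, for $R$ large, with $Y=x$, $\rho=r$, $\tilde A=1$ and $\tilde a=1$. It gives a $\delta$-admissible field $X_R$ on $R/4<r<4R$ with $|X_R-x|\leq\delta r$, where $\delta$ is a fixed negative power of $R$.

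Next we smooth $X_R$ at a scale slightly larger than $\sigma$. The ordered vector $v\in T_p\mathcal G^+$ close to $X_R(p)$ satisfies $v\log\sigma=-\alpha+O(\delta)$. Let $\delta_1\geq\delta^{1/3}$ be the power of $\delta$ given by Lemma \ref{transport} $(ii)$ for its profile, and put $\lambda=\delta_1^{-1/2}R^{-\alpha}$. We apply that lemma with $b=p$ and $|x-p|\leq\lambda$, so that $a(\rho)=-\alpha+O(\delta_1)$. It shows that $X_R(p)-\alpha(x-p)$ lies within $C\delta_1^{1/2}\sigma(x)$ of the convex set of $\delta_1$-ordered vectors of $T_x\mathcal G$.

Convolve $X_R$ with an even, non-negative mollifier of radius $\lambda$. The term $\alpha(x-p)$ averages to zero, so the value of the convolution at $x$ has the same property. By \eqref{bdd} and $\sigma|\nabla W_\beta|\leq CJ$, the convolution satisfies \eqref{X3} on $R/2\leq r\leq2R$. It also satisfies \eqref{X2} and the inequalities in \eqref{X1}, for some $\e>0$. All these bounds survive gluing by a dyadic partition of unity. Call the result $X_0$.

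Finally, put $\psi=X_0\cdot x/r^2$. Then $\psi=1+O(r^{-\e})$. The matrices in $\cK_x$ are symmetric and fix $x$, so $\nabla\psi=O(r^{-1-\e})$. The field $X=X_0/\psi$ has all the required properties. \qed

\section{Proof of Theorem \ref{thm1}}\label{secpf}

Lemma \ref{coer} with $\alpha=1$ gives $(c)\Rightarrow(b)$, and Lemma \ref{sears} gives $(b)\Rightarrow(a)$. It remains to show that $P=P_h$ is not essentially self-adjoint if $h<h_1$ and $h\notin\Sigma$. Take $\alpha$ from Lemma \ref{select} and $X$ from Theorem \ref{field}. Set
\begin{align*}
k=\sigma^{-1},\quad s=\frac{r^{1+\alpha}}{1+\alpha},\quad\tilde X=r^{-1-\alpha}X,\quad\kappa=\frac{\alpha-1}{\alpha+1}\in(0,1).
\end{align*}
For large $r$ we have $\tilde Xs=1$, and $k^2$ is a constant multiple of $s^{1+\kappa}$. We decrease $\e$ so that $\e\leq\kappa$ and the gains $r^{-\e}$ in Theorem \ref{field} may be written $s^{-\e}$.

\subsection{Commutators}
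For a fixed large $s_0$, the flow of $\tilde X$ identifies $\{s>s_0\}$ with $(s_0,\infty)\times\mathbb S^{n-1}$. By \eqref{X1} and Gronwall's inequality in the variable $\log r$, every derivative of this map and of its inverse is polynomially bounded. Multiplying by the square root of the Jacobian and extending by zero, we regard $L^2(\{s>s_0\})$ as a subspace of $L^2(\R\times\mathbb S^{n-1})$. Then $\tilde X+\frac12\dv\tilde X$ becomes $\pa_s$.

Put $P^{(0)}=P$ and $P^{(j+1)}=[\pa_s,P^{(j)}]$. Let $\cD^p$ be the class of operators $\sum_{|\beta|\leq2}c_\beta\sigma^{|\beta|}\pa_x^\beta$ on $\{s>s_0\}$ with $|c_\beta|\leq Cs^pJ^2$.

\begin{lem}\label{comm}
After decreasing $\e$, we have $P^{(j)}\in\cD^{\kappa-(j-1)\e}$ for all $j\geq1$. Moreover, for Schwartz functions $\phi$ supported in $s>s_0$,
\begin{align}\label{mor}
-(\phi,P^{(1)}\phi)\geq-2\alpha\Re(r^{-1-\alpha}\phi,P\phi)-C\int s^{\kappa-\e}\big(\sigma^2|\nabla\phi|^2+J^2|\phi|^2\big)dx.
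\end{align}
\end{lem}

\begin{proof}
Let $\mathcal S^p$ be the class of functions with $|\pa^\beta a|\leq C_\beta s^p(ks^{-\e})^{|\beta|}$. By \eqref{X1}, $\nabla\tilde X\in\mathcal S^{-1}$, and $\tilde X$ maps $\mathcal S^p$ to $\mathcal S^{p-\e}$. By induction, the $j$-th commutator of $\pa_s$ with $\Delta$ has coefficients $c_\beta\in\mathcal S^{\kappa-(j-1)\e}$.

For the potential $V=k^2W_0$, we use
\begin{align}\label{jet}
\tilde XW_\beta=\sum_i\frac{X_i}{r}W_{\beta+e_i}-(2+|\beta|)\alpha r^{-1-\alpha}W_\beta.
\end{align}
Thus $\mathbf W=(W_\beta)_{|\beta|\leq d}$ solves $\tilde X\mathbf W=(N+s^{-1}E)\mathbf W$. Here $E$ is constant and diagonal, and $N$ shifts $|\beta|$ by one and has entries $X_i/r$. The function $\tilde X(X/r)=r^{-2-\alpha}((\nabla X)X-X)$ belongs to $\mathcal S^{-1}$, and it is $O(s^{-1-\e})$ by \eqref{X2}. So $\tilde X^jN$ is both $O(s^{-1-\e})$ and $O(s^{-j\e})$ for $j\geq1$.

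Differentiating the equation and starting from \eqref{X3}, we get $\tilde X^j\mathbf W=O(s^{-1-\e}J^2)$ for all $j\geq1$. On the other hand, $\tilde X^j\mathbf W$ is a sum of products of derivatives of $N$ and of $s^{-1}E$, applied to $\mathbf W$. A non-zero product has at most $d$ factors of the first kind, so $\tilde X^j\mathbf W=O(s^{-(j-d)\e}J)$. These two bounds imply $\tilde X^j\mathbf W=O(s^{-1-j\e'}J^2)$, with $\e'>0$ independent of $j$. The first assertion follows.

If $A\in\cK_x$, then $A-(1+\alpha)\hat x\otimes\hat x\geq-\alpha$. Hence Theorem \ref{field} gives, for $\xi\in\R^n$,
\begin{align}\label{classical}
\xi\cdot(\nabla\tilde X)\xi\geq-r^{-1-\alpha}(\alpha+Cs^{-\e})|\xi|^2,\quad\tilde XV=2\alpha r^{-1-\alpha}V+O(s^{\kappa-\e}J^2).
\end{align}
Integration by parts shows that $-(\phi,P^{(1)}\phi)$ equals
\begin{align*}
\Re\int\Big(2h^2\,\nabla\bar\phi\cdot(\nabla\tilde X)\nabla\phi+h^2\bar\phi\,\nabla\dv\tilde X\cdot\nabla\phi-(\tilde XV)|\phi|^2\Big)dx.
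\end{align*}
We insert \eqref{classical} and $\nabla\dv\tilde X=O(ks^{-1-\e})$. One more integration by parts gives \eqref{mor}.
\end{proof}

\subsection{A positive commutator estimate}
From now on $\e$ is fixed. Put $\nu=\e/28$ and $\eta=\e/4$. For $\tau,M>0$ and $S\geq1$, define on the cylinder
\begin{align*}
\Lambda=-i\pa_s-\tau,\quad g(s)=\big(1+(S/\jap{s})^\eta\big)^{-M},\quad f(t)=\begin{cases}e^{-1/t},&t>0,\\0,&t\leq0.\end{cases}
\end{align*}
Uniformly in $S$, we have $|g^{(j)}|\leq C_j\jap{s}^{-j}g$ and
\begin{align}\label{gprime}
s^{1+\kappa}g'/g\geq cs^\kappa\min\big(1,(S/s)^\eta\big)\geq cs^{\kappa-\eta},\quad s\geq1.
\end{align}

\begin{prop}\label{pos}
There are $c,C>0$, independent of $S$, such that for all $u\in C_c^\infty$ supported in $\{s\geq s_0+2,\ J\leq2s^\nu\}$,
\begin{align}\label{posest}
2\Im\big(gf(\Lambda)u,gf(\Lambda)Pu\big)\geq c\int_{s>s_0}s^{1+\kappa}gg'|f(\Lambda)u|^2-C\mathcal E(u),
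\end{align}
where $\mathcal E(u)=\|gu\|^2+\|gs^{-1-\kappa/2}Pu\|^2+\|gu\|\,\|gs^{-1}Pu\|$.
\end{prop}

\begin{proof}
\emph{Step 1. Functional calculus.} For $j\geq0$, put $f_j(t)=t^{-j}f(t)$ and $u_j=f_j(\Lambda)u$. Then $\Lambda u_{j+1}=u_j$ and $f'=f_2$, and every derivative of $f_j$ is a finite linear combination of the $f_i$. Each $f_j$ is a symbol of order at most $0$. So $f_j(\Lambda)$ is a convolution in $s$ whose kernel decreases rapidly away from $0$. It is bounded on $L^2$ with any weight $g\jap{s}^p$, uniformly in $S$, and the $u_j$ are Schwartz functions.

Put $e(u)=\|gu\|+\|gs^{-1-\kappa/2}Pu\|$. Interior elliptic estimates and the polynomial bounds on $V$ and on the coordinates give, for some $N_0$,
\begin{align}\label{crude}
\|g\jap{s}^{-N_0}u\|_{H^2(\R\times\mathbb S^{n-1})}+\|g\jap{s}^{-N_0}u_j\|_{H^2(\R\times\mathbb S^{n-1})}\leq C_je(u).
\end{align}

There are two regions in which $u_j$ and its derivatives up to order two have norm $O(e(u))$ for \emph{every} weight $g\jap{s}^p$. The first is $\{s\leq s_1\}$, for any fixed $s_1$. This follows from \eqref{crude} and the decay of the kernel. The second is $\{J\geq s^{2\nu}\}$. Indeed, $|\tilde X\log J|\leq C/s$ by \eqref{X3}. So if $(s,\omega)$ lies in this region and $s$ is large, then $u$ vanishes near $[s/2,2s]\times\{\omega\}$, and the decay of the kernel applies again.

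We extend $P$ to the whole cylinder by cutting it off in $s_0<s<s_0+1$, which does not change $Pu$. By the preceding paragraph, we may ignore terms supported in $s\leq s_1$ and replace $J$ by $s^{2\nu}$ in upper bounds.

Expand the coefficients of $P$ in $s$ by Taylor's formula under the convolution integral. This gives
\begin{align}\label{expand}
f_j(\Lambda)Pu=\sum_{l<N_1}\frac{(-i)^l}{l!}P^{(l)}f_j^{(l)}(\Lambda)u+\mathcal R_j,\quad\|g\mathcal R_j\|\leq C_je(u),
\end{align}
for a fixed large $N_1$. The remainder estimate follows from \eqref{crude} and Schur's test. Indeed, by Lemma \ref{comm} the coefficients of $P^{(N_1)}$ on the cylinder are $O(\jap{s}^{C_0-N_1\e})$, with $C_0$ independent of $N_1$.

\emph{Step 2. All $u_j$ are controlled by $u_0$.} Set
\begin{align*}
\mathcal N_j(p)=\|g\jap{s}^pu_j\|,\quad\mathcal M_j(p)=\sum_{|\beta|\leq2}\|gs^pJ^2\sigma^{|\beta|}\pa_x^\beta u_j\|_{L^2(s>s_0+2)}.
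\end{align*}
We first show that for all $j\geq1$ and $p\in\R$,
\begin{align}\label{interp}
\mathcal N_j(p)\leq C\mathcal N_0(p+\nu)+C\|gu\|.
\end{align}
Put $w_i=g\jap{s}^{p+\nu-i\nu/j}$ and $n_i=\|w_iu_i\|$. For $i\geq1$,
\begin{align*}
n_i^2=(w_i^2u_i,\Lambda u_{i+1})\leq n_{i-1}n_{i+1}+Cn_in_{i+1}.
\end{align*}
So $n_i\leq\theta n_{i-1}+C_\theta n_{i+1}$ for every $\theta>0$. By induction, $n_j\leq n_0+C_In_I$ for every $I>j$. For large $I$ we have $w_I\leq g$, and hence $n_I\leq C\|gu\|$. This proves \eqref{interp}.

Now let $p\leq p_0=(\kappa-\e)/2$. Use the elliptic estimate for $\Delta$ on balls of radius $\sigma$, the identity $h^2\sigma^2\Delta=W_0-\sigma^2P$, and then \eqref{expand} to express $Pu_j$. We get
\begin{align*}
\mathcal M_j(p)&\leq C\mathcal N_j(p+6\nu)+C\|g\jap{s}^{p+4\nu-1-\kappa}Pu_j\|+Ce(u)\\
&\leq C\mathcal N_0(p+7\nu)+C\sum_i\mathcal M_i(p+4\nu-1)+Ce(u),
\end{align*}
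with a finite sum over $i$. After finitely many iterations, \eqref{crude} bounds the remaining terms $\mathcal M_i$. Thus
\begin{align}\label{err}
\mathcal M_j(p_0)^2\leq C\int_{s>s_0}s^{\kappa-\e/2}g^2|u_0|^2+C\mathcal E(u).
\end{align}
We call a term an \emph{error} if it is bounded by the right hand side of \eqref{err}. In particular, $(gu_i,gDu_j)$ is an error if $D\in\cD^{\kappa-\e}$.

\emph{Step 3. The commutator.} Insert \eqref{expand} with $j=0$ into the left hand side of \eqref{posest}. The remainder and the terms with $l\geq2$ are errors.

Since $\nabla s=k^2\tilde X+O(ks^{-\e})$, the term $l=0$ is, up to errors,
\begin{align*}
4h^2\int gg'\,\Im(\bar u_0\nabla s\cdot\nabla u_0)dx=4h^2\big(\psi u_0,(\Lambda+\tau)\psi u_0\big)+\text{error}.
\end{align*}
Here $\psi=k(gg')^{1/2}$, cut off smoothly to $s>s_0$. It satisfies $|\psi^{(j)}|\leq C_jg\jap{s}^{\kappa/2-j}$. Choose a real symbol $\zeta$ of order one with $\zeta=0$ on $[0,\infty)$ and $t+\zeta(t)\geq-\tau/2$. As $\zeta(\Lambda)u_0=0$,
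\begin{align*}
\big(\psi u_0,(\Lambda+\tau)\psi u_0\big)\geq\frac\tau2\|\psi u_0\|^2-\big(\psi u_0,[\zeta(\Lambda),\psi]u_0\big).
\end{align*}
The commutator gains a factor $\jap{s}^{-1}$. So the last term is $O(\mathcal N_0((\kappa-1)/2)^2)$, which is an error.

The term $l=1$ is $-2\Re(\Lambda u_1,g^2P^{(1)}u_2)$. By Lemma \ref{comm}, $[\Lambda,g^2P^{(1)}]\in g^2\cD^{\kappa-\e}$ and $[g,P^{(1)}]\in g\cD^{\kappa-1}$. Up to errors, this term is therefore $-2(gu_1,P^{(1)}gu_1)$. By \eqref{mor} it is bounded from below, up to errors, by
\begin{align*}
-4\alpha\Re(r^{-1-\alpha}gu_1,Pgu_1).
\end{align*}
By $[P,g]\in g\cD^\kappa$ and \eqref{expand}, we may replace $Pgu_1$ by $gf_1(\Lambda)Pu$ here. What remains is $O(\|gu\|\,\|gs^{-1}Pu\|)$, again an error.

We have proved \eqref{posest} up to the integral in \eqref{err}. By \eqref{gprime} and $\eta<\e/2$, the main term absorbs the part $s>s_1$ of this integral, for a large $s_1$ independent of $S$. The other part is $O(e(u)^2)$.
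\end{proof}

\subsection{Localization to the open channels}
Since $h>h_\alpha$, the region where $J$ is large acts as a barrier, even where $V$ is very negative. Put
\begin{align*}
\Theta=\chi(J/s^\nu)\big(1-\chi(s/(s_0+2))\big).
\end{align*}

\begin{lem}\label{cut}
If $u,Pu\in L^2$, then $\|[P,\Theta]u\|\leq C(\|u\|+\|Pu\|)$. Moreover, there is an integer $I$, independent of $M$ and $S$, such that if $P^iu\in L^2$ for all $i$, then
\begin{align*}
\|g[P,\Theta]u\|\leq C\sum_{i=0}^I\|g\sigma^{2i}P^iu\|,
\end{align*}
with $C$ independent of $S$.
\end{lem}

\begin{proof}
Let $w>0$ be locally Lipschitz and polynomially bounded, with $|\nabla w|\leq Kkw$. We claim that
\begin{align}\label{agmon}
\|w\sigma\nabla u\|+\|wJ^{\frac1{d+2}}u\|\leq C_K\|w\sigma^2Pu\|+C_K\|w1_{\{J\leq C_K\}}u\|.
\end{align}
For real compactly supported Lipschitz $\psi$ we have $Q_h(\psi u)=\Re(\psi^2u,Pu)+h^2\|u\nabla\psi\|^2$. Apply this and Lemma \ref{coer} with $\psi=w\sigma(1+r/L)^{-N}\chi(r/L')$, where $N$ is large and $L\geq N$, and let $L'\to\infty$. By \eqref{mest}, $J^{1/(d+2)}\leq C(1+m/k)$. Hence the term $C\|k\psi u\|^2$ is absorbed by $c\|m\psi u\|^2$, except on a set $\{J\leq C_K\}$. The Cauchy--Schwarz inequality and $L\to\infty$ give \eqref{agmon}.

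The derivatives of $\Theta$ are supported in the union of $\{J\geq s^\nu\}$ and a compact set. Thus, with $q=2/\nu$,
\begin{align*}
|[P,\Theta]u|\leq C\min(k^2,J^q)(|u|+\sigma|\nabla u|).
\end{align*}
The first assertion follows from \eqref{agmon} with $w=\min(k^2,J^q)$. For the second, apply \eqref{agmon} successively to $P^iu$, $i=0,1,\dots$, with $w=g\sigma^{2i}J^{q-i/(d+2)}$, until the exponent of $J$ is no longer positive.
\end{proof}

\subsection{End of the proof}
Fix $M$ with $M\eta\geq2I+2$. Then
\begin{align}\label{gsmall}
g\jap{s}^{-p}\leq S^{-p},\quad0\leq p\leq2I+2.
\end{align}

We first construct outgoing initial states. Take $x_j$, $k_j$ and $W_\infty$ from \eqref{Winf}. We may assume that $\hat x_j\to e$. Since $W_\beta(x_j)\to\pa^\beta W_\infty(0)$, \eqref{X3} and \eqref{jet} imply $e\cdot\nabla W_\infty=0$. Rescaling Lemma \ref{coer} shows that $-h^2\Delta+W_\infty$ is bounded from below. Its greatest lower bound $-E$ is negative because $h(W_\infty)>h$.

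The transverse operator $-h^2\Delta+W_\infty$ on $e^\perp$ has the same greatest lower bound, and it is essentially self-adjoint by Lemma \ref{sears}. (For $n=1$ it is the number $-E$.) So it has approximate eigenfunctions in $C_c^\infty(e^\perp)$ at the energy $-E$. Fix $\tau=\sqrt E/(2h)$, and multiply them by $e^{2i\tau e\cdot y}$ and a wide cut-off function of $e\cdot y$. For every $\lambda\in(0,1)$ we obtain $\phi\in C_c^\infty(\R^n)$ with
\begin{align*}
\|\phi\|=1,\quad\|(-h^2\Delta+W_\infty)\phi\|+\|(-ie\cdot\nabla-2\tau)\phi\|\leq\lambda.
\end{align*}
Put $\phi_j(x)=k_j^{n/2}\phi(k_j(x-x_j))$ and $S=s(x_j)$. For large $j$ we have $\Theta\phi_j=\phi_j$ and
\begin{align}\label{data}
\|P\phi_j\|\leq C\lambda S^{1+\kappa},\quad\|P^i\phi_j\|\leq C_{\lambda,i}S^{i(1+\kappa)},\quad\|(\Lambda-\tau)\phi_j\|\leq2\lambda.
\end{align}
Since $f$ is Lipschitz, $\|f(\Lambda)\phi_j-f(\tau)\phi_j\|\leq C\lambda$. Also $g\to2^{-M}$ on the support of $\phi_j$. So for small $\lambda$ and large $j$,
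\begin{align*}
\|gf(\Lambda)\phi_j\|^2\geq b_0:=4^{-M-1}f(\tau)^2.
\end{align*}

Suppose that $P$ is essentially self-adjoint. Set
\begin{align*}
u(t)=e^{-it\overline P}\phi_j,\quad b(t)=\|gf(\Lambda)\Theta u(t)\|^2\leq1.
\end{align*}
The norms $\|P^iu(t)\|$ do not depend on $t$. Each $u(t)$ is a limit of functions in $C_c^\infty$ in the graph norm of $P$. By the first part of Lemma \ref{cut} and Fatou's lemma, \eqref{posest} holds for $\Theta u(t)$. By the second part, \eqref{gsmall} and \eqref{data},
\begin{align*}
\|g[P,\Theta]u(t)\|\leq C_\lambda,\quad\mathcal E(\Theta u(t))\leq C\lambda S^\kappa+C_\lambda.
\end{align*}
As $b'=2\Im(gf(\Lambda)\Theta u,gf(\Lambda)\Theta Pu)$, we obtain
\begin{align*}
b'(t)\geq c\int_{s>s_0}s^{1+\kappa}gg'|f(\Lambda)\Theta u(t)|^2-C\lambda S^\kappa-C_\lambda.
\end{align*}
Choose $\mu>0$, independent of $\lambda$ and $j$, so that $g^2\leq b_0/4$ for $|s|\leq\mu S$ when $S$ is large. By the decay of the kernel of $f(\Lambda)$, the region $s<-\mu S$ also contributes at most $b_0/4$ to $b(t)$ when $S$ is large. For $s\geq\mu S$, \eqref{gprime} and $\eta\leq\kappa$ give $s^{1+\kappa}g'/g\geq cS^\kappa$. Hence
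\begin{align*}
b'(t)\geq c_1S^\kappa\big(b(t)-b_0/2\big)-C\lambda S^\kappa-C_\lambda,
\end{align*}
where $c_1$ and $C$ do not depend on $\lambda$, $j$ or $t$. Choose $\lambda$ small and then $j$ large. Since $\kappa>0$, we get $b'(t)\geq1$ whenever $b(t)\geq b_0$. As $b(0)\geq b_0$, this contradicts $b\leq1$. \qed

\section{Proof of Theorem \ref{thm2} and Corollary \ref{cor1}}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Theorem \ref{thm1} and \eqref{mest}, it suffices to show that $h_1=0$ if and only if $V\geq-\eta m^2-C_\eta\jap{x}^2$ for every $\eta>0$. Recall that $h_1=0$ means that all elements of $\cL_1$ are non-negative.

If the inequality fails for some $\eta$, there are $x_j$ with $V(x_j)\leq-\eta m(x_j)^2-j\jap{x_j}^2$. Since $|V|\leq m^2$, we have $m(x_j)/\jap{x_j}\to\infty$. A subsequence of $V_{x_j}$ then converges to some $W\in\cL_1$ with $W(0)\leq-\eta$.

Conversely, let $W=\lim V_{x_j}\in\cL_1$ and $W(y)<0$. At the points $x_j'=x_j+y/m(x_j)$ we have $m(x_j')\asymp m(x_j)$, $V(x_j')\leq-c\,m(x_j')^2$ and $m(x_j')/|x_j'|\to\infty$. So the inequality fails for $\eta<c$.
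\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose that the part of degree $d$ is negative at a unit vector $e$. Then $m(je)\asymp j^{d/2}$ and $V_{je}\to-1$. Hence $h_\alpha=\infty$ for $1\leq\alpha<d/2$. For $\alpha\geq d/2$, the set $\cL_\alpha$ is empty by \eqref{mest}. Thus $\Sigma=\emptyset$ and $h_1=\infty$, and Theorem \ref{thm1} applies. The case $V\geq0$ is covered by Lemma \ref{sears}.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

Let $n=2$ and $p(x,\xi)=|\xi|^2+V(x)$. For large $r$, the critical values of $V$ on the circle of radius $r$ are finitely many semialgebraic functions of $r$. Choose $M\geq1$ so that each of them is either eventually larger than $-Mr^2$, or asymptotic to $-cr^{2\alpha}$ with $c>0$ and a rational $\alpha>1$.

For large $R$, the set $F=\{r>R,\ V<-Mr^2\}$ has finitely many components. Each component $\Omega$ is the whole exterior region, or the region between two semialgebraic curves. It meets the circle of radius $r$ in an arc $I(r)$, possibly the full circle, and
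\begin{align*}
\max_{I(r)}|V|\asymp r^{2\alpha},\quad|I(r)|\asymp r^\gamma\quad(r\to\infty),
\end{align*}
where $\alpha>1$ and $\gamma$ are rational and depend on $\Omega$. We call $\Omega$ \emph{wide} if $\alpha+\gamma\geq0$. The theorem follows from Theorem \ref{thm1} and the next two lemmas.

\begin{lem}
If no component is wide, then $h_1=0$ and almost every trajectory exists for all time.
\end{lem}

\begin{proof}
If $h_1>0$, some element of $\cL_1$ is negative on a disc. Then there are discs $B(y_j,c/m_j)$ on which $V\leq-cm_j^2$, with $|y_j|\to\infty$ and $m_j/|y_j|\to\infty$. Infinitely many of them lie in one component. For this component $|y_j|^\alpha\geq cm_j$ and $|y_j|^\gamma\geq c/m_j$, so it is wide. Thus $h_1=0$.

Since $\alpha+\gamma<0$ for all components, $\int_F|V|^{1/2}r^{-1}dx<\infty$. For each $x$ and $E>0$, the set $\{\xi\mid|p(x,\xi)|\leq E\}$ has area at most $2\pi E$. Hence $G=1_F(x)|\xi|/r$ is integrable over $\{|p|\leq E\}$. By Liouville's theorem, for almost every initial point, $G$ is integrable along the trajectory over every bounded part of its interval of existence. Outside $F$, conservation of energy gives $|\xi|\leq C\jap{x}$. Therefore $|\frac{d}{dt}\log\jap{x}|\leq2G+C$, and these trajectories cannot leave every compact set in finite time.
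\end{proof}

\begin{lem}
If some component $\Omega$ is wide, then $h_1>0$ and the trajectories starting in a non-empty open set reach infinity in finite time.
\end{lem}

\begin{proof}
Define $\sigma$, $k$, $J$, $s$, $\kappa$ and $\tilde X$ as before, with the exponent $\alpha$ of $\Omega$. The boundary curves of $\Omega$ are asymptotically radial, and $|I(r)|\geq c\sigma$. So each point of $\Omega$ with $r$ large lies within $C\sigma$ of a disc of radius $c\sigma$ contained in $\Omega$. On this disc $|V|\leq Ck^2$. Equivalence of norms on polynomials gives $J\leq C$ on $\Omega$. At a minimum point of $V$ on $I(r)$ we thus have $-V\asymp m^2\asymp r^{2\alpha}$. Hence \eqref{alg} fails and $h_1>0$.

Put $q=\tilde X\cdot\xi$. Along a trajectory with $|p|\leq1$ and $x\in\Omega$, we have $|\xi|\leq Ck$. For large $s$, \eqref{classical} and \eqref{X1} give
\begin{align*}
\dot q\geq-Cs^{\kappa-\e},\quad\dot s=2k^2\big(q+O(s^{-\e})\big),\quad|q|\leq2|\xi|/k.
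\end{align*}
At a minimum point on $I(r)$, with $\xi=|V|^{1/2}\hat x$, we have $p=0$ and $q>2q_0$, where $q_0>0$ does not depend on the large radius $r$. Start in a small neighbourhood of such a point. As long as $x\in\Omega$ and $q\geq q_0$, we have
\begin{align*}
\dot s\geq cs^{1+\kappa},\quad dq/ds\geq-Cs^{-1-\e},\quad V\leq1-q_0^2k^2/4<-2Mr^2.
\end{align*}
If the initial radius is large, the second inequality keeps $q$ above $3q_0/2$, and the third keeps $x$ in $\Omega$. The first shows that $s$ becomes infinite in finite time.
\end{proof}

\appendix

\section{An example at an exceptional value}\label{app}

\begin{prop}
There is a real polynomial $V$ on $\R^3$ such that, for $h=1$, condition $(a)$ of Theorem \ref{thm1} holds and condition $(b)$ fails.
\end{prop}

\begin{proof}
Write $x=(t,x')\in\R\times\R^2$, $\omega=1+t^2$ and $(y,z)=\omega^3x'$. With a small constant $c_0>0$, define the polynomials
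\begin{align*}
\Phi=\tfrac12y^2(1+z^2)^3+\tfrac12\omega^{-2}z^2,\quad V=|\nabla_{x'}\Phi|^2-\Delta_{x'}\Phi-c_0\omega z^2.
\end{align*}
For $u=e^{-\Phi}\varphi$ we have
\begin{align}\label{gs}
Q_1(u)=\|\pa_tu\|^2+\int\big(\omega^6|\nabla_{y,z}\varphi|^2-c_0\omega z^2|\varphi|^2\big)e^{-2\Phi}dx.
\end{align}
For fixed $t$, let $\mu$ be the probability measure proportional to $e^{-2\Phi}dydz$. In the variables $Y=y\jap{z}^3$ and $z$, it is the product of a Gaussian measure $\gamma$ and a probability measure $\nu$ proportional to $\jap{z}^{-3}e^{-z^2/\omega^2}dz$. Note that $\int z^2d\nu\asymp\log(1+\omega)$.

Put $\varphi_0(z)=\int_0^1\varphi\,dY$. The Gaussian Poincar\'e inequality and differentiation under the integral give
\begin{align*}
\jap{z}^6\int|\varphi-\varphi_0|^2d\gamma+|\varphi_0'|^2\leq C\int|\nabla_{y,z}\varphi|^2d\gamma.
\end{align*}
The density $\nu'$ of $\nu$ satisfies $\sup_{a>0}(\int_a^\infty z^2\nu'dz)(\int_0^adz/\nu')\leq C\omega^4$. So the weighted Hardy inequality \cite{Mu} gives
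\begin{align*}
\int z^2|\varphi_0-\varphi_0(0)|^2d\nu\leq C\omega^4\int|\varphi_0'|^2d\nu.
\end{align*}
Also $|\varphi_0(0)|^2\leq C\int(|\varphi_0|^2+|\varphi_0'|^2)d\nu$. Altogether,
\begin{align*}
\int z^2|\varphi|^2d\mu\leq C\log(1+\omega)\int|\varphi|^2d\mu+C\omega^4\int|\nabla_{y,z}\varphi|^2d\mu.
\end{align*}
For small $c_0$, \eqref{gs} yields $Q_1(u)\geq-C\int\omega\log(1+\omega)|u|^2$. By Lemma \ref{sears}, $(a)$ holds.

Let $\psi_t$ be $e^{-\Phi}$ normalized in $L^2(dx')$. Since $|\pa_t\Phi|\leq C\Phi$ and $\int\Phi^2d\mu\leq C$, we have $\|\pa_t\psi_t\|_{L^2(dx')}\leq C$. For large $R$, the Schwartz functions $u_R=\chi(t-R)\psi_t$ therefore satisfy
\begin{align*}
Q_1(u_R)\leq C-cR^2\log R,\quad\|\jap{x}u_R\|^2\leq CR^2.
\end{align*}
Condition $(b)$ would extend to Schwartz functions by density, so it fails.
\end{proof}

\end{document}
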